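# Expansive diffeomorphisms of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every sphere of sufficiently large dimension admits an expansive $C^\infty$ diffeomorphism. The examples are quasi-Anosov, hence robustly expansive, and they are isotopic to the identity.

## 1. Introduction

A homeomorphism $f$ of a compact metric space is *expansive* if there is $\delta>0$ such that $\sup_{j\in\mathbb Z}d(f^jx,f^jy)>\delta$ whenever $x\ne y$. A diffeomorphism of a closed manifold is *quasi-Anosov* if no nonzero tangent vector has a bounded full $Df$-orbit. Mañé [15, 16] proved that the quasi-Anosov diffeomorphisms form the $C^1$-interior of the expansive ones.

The question of which spheres admit expansive homeomorphisms goes back, for $S^2$, to the 1950s. The known results are negative.

* There are no expansive homeomorphisms of $S^1$ (Jakobsen–Utz [12]) or of $S^2$ (Hiraide [10], Lewowicz [14]).
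* Franks and Robinson [8] found the first quasi-Anosov diffeomorphism that is not Anosov, on $\mathbb T^3\#\mathbb T^3$. In dimensions 3 and 4 such diffeomorphisms force an infinite fundamental group (Rodriguez Hertz–Ures–Vieitez [19]). Fisher and Rodriguez Hertz [7] classified them in dimension 3.
* Artigue [1] records the case of homeomorphisms of $S^3$ as open. For higher spheres, Choudhuri, Faraco and Yadav [3] report no known general result, and they rule out certain maps induced by affine maps.

I know of no earlier expansive homeomorphism on any simply connected closed manifold of positive dimension.

**Theorem A.** *There is $n_0$ such that, for every $n\ge n_0$, the sphere $S^n$ admits a $C^\infty$ quasi-Anosov diffeomorphism isotopic to the identity. In particular, $S^n$ carries a nonempty $C^1$-open set of expansive diffeomorphisms.*

By [16], every quasi-Anosov diffeomorphism is the restriction of another diffeomorphism to a hyperbolic invariant submanifold. Thus spheres occur as hyperbolic sets. The constant $n_0$ given by the proof is very large, and the case of $S^3$ remains open.

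**Method.** The starting point is Iakovoglou's realisation of Smale orders [11], which builds on Béguin–Bonatti–Yu [2]. One fixes the order in advance, builds a hyperbolic plug for each of its elements by local surgery, and arranges transversality afterwards along the wandering orbits.

For a quasi-Anosov diffeomorphism, the unstable dimension cannot decrease along a connecting orbit. For a gradient flow it does decrease. We therefore replace the critical sets of a gradient flow on $S^n$ by plugs that look the same from outside but have their unstable dimensions in the opposite order (§§4–6). The general-position gluing of [11] is replaced by an h-principle (§3).

Other ideas used are Gromov's convex integration [9], Lewowicz's quadratic forms [13], McMullen's Cantor sets of circles [17], the cellular horseshoes of Shub–Sullivan [20], Wilson's plug [21], and the solenoids in Euclidean space of Ding–Liu–Wang–Yao [5].

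## 2. Conventions

A *system* on a manifold $P$ is a smooth vector field that is 1-periodic in time. We regard it as a flow on $\hat P=P\times\mathbb R/\mathbb Z$, and write $\mathcal T$ for the pullback of $TP$. Products of systems and of invariant sets are taken over the common time circle.

A *piece* is a compact invariant set $\Lambda\subset\hat P$ with a hyperbolic splitting $\mathcal T=E^s\oplus E^u$ of constant ranks $s,u$. We call $u$ its *index*.

A *Morse decomposition* is a list $\Lambda_1,\dots,\Lambda_l$ of disjoint compact invariant sets such that every bounded full orbit either lies in one of them, or runs from some $\Lambda_j$ to some $\Lambda_i$ with $i<j$. We use the following standard facts, on a closed manifold or a compact trapping region [4, 6].

* Replacing a Morse set by a Morse decomposition of it gives a Morse decomposition.
* There is a smooth Lyapunov function $\lambda$, constant on each $\Lambda_i$, with values increasing in $i$, and with $\dot\lambda<0$ elsewhere.

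A *filtration* is a sequence of compact smooth domains $W_i$, with the flow pointing inward, such that $W_0=\emptyset$, $W_{i-1}\subset\operatorname{int}W_i$, $W_l$ is the whole space, and $\Lambda_i\subset W_i\setminus W_{i-1}$. The closure of $W_i\setminus W_{i-1}$ is the $i$-th *slab*. Sublevel sets of $\lambda$ give a filtration.

On $P=\mathbb R^m$ or $S^1\times\mathbb R^m$, the coordinates trivialise $\mathcal T$. A piece is then called

* *framed* if $E^s$ is homotopic, through subbundles of $\mathcal T|_\Lambda$, to a constant subspace;
* *tame* if $E^s$ is homotopic to a subbundle $E$ with $V^-\subset E\subset V^+$, where $V^\pm$ are constant subspaces of dimension $s\pm1$.

Using $E^u$ instead gives the same notions, because $E^u$ is homotopic to $(E^s)^\perp$. The product of a tame piece and a hyperbolic linear field is tame.

A bundle is *almost trivial* if it is the sum of a trivial bundle and a line subbundle of the trivial plane bundle. A tame piece has almost trivial $E^u$.

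**Lemma 1.**
(a) *If $E^u(\Lambda)$ is almost trivial, then the product of $\Lambda$ with a linear sink of dimension at least $u+1$ is tame.*
(b) *Suppose $E^s(\Lambda)$ is trivial of rank at most 4, and $\Lambda'$ is tame (respectively framed) of index at least 5. Then $\Lambda\times\Lambda'$ is tame (respectively framed).*

*Proof.* Two monomorphisms $j_0,j_1$ with independent images are homotopic through the monomorphisms $\cos\theta\,j_0+\sin\theta\,j_1$.

For (a), use this to move $E^u$ into the new coordinates, with image between $\mathbb R^{u-1}$ and $\mathbb R^{u+1}$.

For (b), first put $E^s(\Lambda')$ in the position given by the definition. It then lies in a constant subspace of codimension at least 4 in its factor. Move $E^s(\Lambda)$ onto a constant subspace of that factor which is independent of this one. ∎

## 3. Gluing

**Lemma 2.** *Let $U\subset\mathbb R^n$ be an open ball. Let $C,C'\subset U\times\mathbb R^n$ be closed sets whose fibres are linear subspaces with $\dim C_x+\dim C'_x\le n-1$. Let $\ell\neq0$ be a linear form, and let $v:U\to\ker\ell$ be smooth with compact support. Suppose*
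$$(I+v(x)\otimes\ell)\,C_x\cap C'_x=0\quad\text{for all }x.$$
*Then there is a diffeomorphism $\varphi$ of $U$, compactly isotopic to the identity and arbitrarily $C^0$-close to it, with $D\varphi(C_x)\cap C'_{\varphi(x)}=0$ for all $x$.*

*Proof.* The set
$$\Omega=\{(x,w)\in U\times\ker\ell:\ (I+w\otimes\ell)C_x\cap C'_x=0\}$$
is open. By hypothesis, $C_x\cap C'_x\cap\ker\ell=0$. So the complement of $\Omega_x$ in $\ker\ell$ is
$$\{c'-c:\ c\in C_x,\ c'\in C'_x,\ \ell(c)=\ell(c')=1\}.$$
This is empty or an affine subspace of dimension at most $n-3$. Hence $\Omega_x$ is connected and dense in $\ker\ell$.

Fix $x_0\in\operatorname{supp}v$. Choose a path in $\Omega_{x_0}$, starting at $v(x_0)$, whose convex hull contains a neighbourhood of $0$. For $x$ near $x_0$, translate it by $v(x)-v(x_0)$ and traverse it out and back. Shorten these loops to the constant loop $v(x)$ near the edge of the neighbourhood.

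Concatenating finitely many such families gives a smooth family of loops $c_x$ in $\Omega_x$, based at $v(x)$ and identically zero for $x$ outside a compact set. The convex hull of every $c_x$ contains $0$. For $x\notin\operatorname{supp}v$ this holds because the base point is $0$.

Given $\delta>0$, near each $x$ there is a positive smooth probability density on $\mathbb R/\mathbb Z$ for which the mean of $c_x$ has norm less than $\delta$. Patch these densities by a partition of unity, reparametrise the loops accordingly, and subtract their means. For small $\delta$ we obtain loops $\gamma(x,\cdot)$ in $\Omega_x$ with mean zero, vanishing for $x$ outside a compact set.

Put
$$\varphi(x)=x+\frac1N\int_0^{N\ell(x)}\gamma(x,t)\,dt .$$
This map preserves the level sets of $\ell$. For large $N$ it is a compactly supported $C^1$-small perturbation of the identity on each of them. So it is a diffeomorphism, and scaling the integral gives the isotopy. Finally,
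$$\varphi(x)=x+O(1/N),\qquad D\varphi(x)=I+\gamma(x,N\ell(x))\otimes\ell+O(1/N).$$
Since $C$ and $C'$ are closed, the conclusion follows by compactness. ∎

**Theorem B.** *Suppose a system on a closed $n$-manifold $M$ has a Morse decomposition into pieces with stable ranks $s_1<\dots<s_l$. Let $f$ be its time-one map and $\Lambda\subset M$ the union of the pieces at time $0$. Suppose $Df$ is homotopic, through smooth bundle automorphisms over $f$ that equal $Df$ on a fixed neighbourhood of $\Lambda$, to an automorphism $F$ with no nonzero bounded orbit. Then $f$ is isotopic to a quasi-Anosov diffeomorphism.*

*Proof.* **Step 1: factorisation.** Write $F=G\circ Df$. Every orbit spends only finitely many steps outside a given neighbourhood of $\Lambda$. So we may divide $G$ and its homotopy by $\det^{1/n}$ without changing which orbits are bounded.

Cover the support of the homotopy by finitely many coordinate balls $U$, with closures disjoint from $\Lambda$, so small that
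$$\max_{\bar U}\lambda\circ f<\min_{\bar U}\lambda.\tag{1}$$
Subdividing the homotopy writes $G$ as a product of factors $\exp\xi$, with $\xi$ small and traceless. A partition of unity splits each into commuting factors $\exp(\rho\,\xi)$, each supported in one ball.

The Lie algebra $\mathfrak{sl}_n$ has a basis of matrices $v_b\otimes\ell_b$ with $\ell_b(v_b)=0$. The map $(t_b)\mapsto\prod_b(I+t_bv_b\otimes\ell_b)$ is a chart of $SL_n$ near $I$. Hence $G=G_N\cdots G_1$, where each $G_k$ has the form $I+v\otimes\ell$ of Lemma 2 in one of the balls.

**Step 2: induction.** We construct $C^0$-small diffeomorphisms $\varphi_k$, supported in these balls, such that
$$F_k=G_N\cdots G_{k+1}\,Df_k,\qquad f_k=\varphi_k\cdots\varphi_1f,$$
has no nonzero bounded orbit. Smallness ensures that $\lambda\circ f_k<\lambda$ off $\Lambda$ and that (1) persists. In particular, each orbit visits each ball at most once.

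Suppose $F_{k-1}$ has been constructed. Let $E^+$ and $E^-$ be its sets of forward bounded and backward bounded vectors.

These sets are closed. Indeed, there is $K$ with $|F_{k-1}^jv|\le K|v|$ for all $v\in E^+$ and $j\ge0$. Otherwise there would be vectors $v_i\to0$ with $\sup_{j\ge0}|F_{k-1}^jv_i|=1$, and times $j_i\to\infty$ with $|F_{k-1}^{j_i}v_i|\ge1/2$. A limit of the vectors $F_{k-1}^{j_i}v_i$ would have a nonzero bounded orbit. The same argument applies to $E^-$.

A point $x\notin\Lambda$ runs from some $\Lambda_j$ to some $\Lambda_i$ with $i<j$. By invariance and closedness,
$$\dim E^+_x+\dim E^-_x\le s_i+(n-s_j)\le n-1 .$$
Apply Lemma 2 to $G_k$, with
$$C=Df_{k-1}(E^-),\qquad C'=(G_N\cdots G_{k+1})^{-1}E^+,$$
and call the result $\varphi_k$.

A bounded $F_k$-orbit that avoids the ball is an $F_{k-1}$-orbit. One that visits the ball does so once, and gives a vector in $D\varphi_k(C)\cap C'$. In both cases it is zero. This completes the induction, and $f_N$ is quasi-Anosov. ∎

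**Proposition 3.** *Suppose a system on a closed manifold has a Morse decomposition into pieces $\Lambda_i$ with strictly increasing stable ranks, and a filtration $(W_i)$. Suppose that near the $i$-th slab there are smooth subbundles $V_i^-\subset V_i^+\subset\mathcal T$ such that*

1. *$V_i^+\subset V_{i+1}^-$ near $\partial W_i$;*
2. *over $\Lambda_i$, the bundle $E^s$ is homotopic to a subbundle $E_i$ with $V_i^-\subset E_i\subset V_i^+$.*

*Then the time-one map is isotopic to a quasi-Anosov diffeomorphism.*

*Proof.* Fix a metric, and identify quadratic forms on $\mathcal T$ with symmetric operators. A dot denotes the derivative along the linearised flow $\Phi_t$.

**Step 1: a form that increases on its kernel.** On the $i$-th slab choose a function $h_i$ with $h_i=0$ on $\Lambda_i$, $\dot h_i>0$ elsewhere, $h_i<-1$ on $\partial W_i$, and $h_i>1$ on $\partial W_{i-1}$. To obtain it, add to $\lambda(\Lambda_i)-\lambda$ functions that are supported in boundary collars and monotone along the flow. Let $\eta$ be smooth and nondecreasing, with $\eta(t)=t$ near $0$ and $\eta(t)=\pm1$ for $\pm t\ge1$.

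Smooth $E_i$ and extend it to a neighbourhood of $\Lambda_i$, keeping it between $V_i^\pm$. Let $\chi$ be a cutoff supported there and equal to 1 near $\Lambda_i$. On $Z_i=V_i^+\ominus V_i^-$, let $J$ be $-1$ on $E_i\cap Z_i$ and $+1$ on its orthogonal complement. Define
$$Q=-1\ \text{ on }V_i^-,\qquad Q=\eta(h_i)+\varepsilon\chi J\ \text{ on }Z_i,\qquad Q=+1\ \text{ on }(V_i^+)^\perp .$$
The two definitions near $\partial W_i$ differ only on $V_{i+1}^-\ominus V_i^+$. There, in a thin collar, interpolate by a scalar that increases from $-1$ to $1$ along the flow and crosses zero with positive derivative.

For small $\varepsilon$, every vanishing eigenvalue of $Q$ has positive derivative. Indeed, $Q$ is invertible on $\Lambda_i$, we have $\dot h_i>0$ off $\Lambda_i$, and $\dot h_i$ is bounded below on $\operatorname{supp}d\chi$. Thus
$$\dot Q(v)>0\quad\text{for }0\ne v\in\ker Q.\tag2$$

**Step 2: adaptation to the pieces.** For large $\tau$, the form
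$$Q'(v)=\int_0^\tau\big(|\Phi_tv|^2-|\Phi_{-t}v|^2\big)\,dt$$
has derivative $|\Phi_\tau v|^2+|\Phi_{-\tau}v|^2-2|v|^2$, which is positive definite near the pieces. It is negative on $E^s$ and positive on $E^u$.

The negative bundle of $Q$ over $\Lambda_i$ is $E_i$. By hypothesis 2, $Q$ and $Q'$ are therefore homotopic through nondegenerate forms near $\Lambda_i$. Cutting off this homotopy, we may assume $Q=Q'$ near the pieces, without affecting (2).

**Step 3: the automorphism $F$.** Let $\beta\ge0$ vanish near the pieces and equal 1 wherever $\dot Q$ is not positive definite. Add the term $K\beta Qv$ to the linearised equation. The derivative of $Q$ becomes $\dot Q(v)+2K\beta|Qv|^2$. By (2) and compactness, this is positive definite for large $K$.

The new time-one map $F$ satisfies $Q(Fv)-Q(v)\ge c|v|^2$ with $c>0$. On a bounded orbit this forces $\sum_j|F^jv|^2<\infty$. The nondecreasing sequence $Q(F^jv)$ then tends to $0$ at both ends, so $v=0$. Letting $K$ decrease to $0$ gives the homotopy required in Theorem B. ∎

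## 4. Plugs

A *plug of type $(a,b)$* is a system on $\mathbb R^{a+b}$, with a Morse decomposition into pieces, that equals a hyperbolic linear field with $a$ expanding and $b$ contracting directions outside a compact set. A *round plug* is such a system on $S^1\times\mathbb R^b$ that equals $(0,-z)$ outside a compact set. We use three elementary operations.

**Suspension.** If $\Theta$ is compactly isotopic to the identity, then $e^B\circ\Theta$ is the time-one map of a system equal to the linear field $B$ outside a compact set. Use the flow $e^{tB}\circ\Theta_t$, with $\Theta_t$ stationary near $t=0,1$. By conjugation, the same holds for $\Theta\circ e^B$.

**Stabilisation.** We may multiply a plug by a linear sink and cut it off in the new coordinates. The bounded orbits are unchanged.

**Changing the linear field.** The field at infinity may be replaced by any other of the same type. After linear coordinate changes, both fields satisfy $\dot q\ge c|x|^2$ for $q=|x_+|^2-|x_-|^2$. Interpolate convexly between them on $R\le|x|\le2R$. Outside a fixed ball we have
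$$\dot q\ge c|x|^2\ge c'\,\Big|\frac{d}{dt}|x|^2\Big|,$$
with constants independent of $R$. A bounded orbit therefore visits that ball at arbitrarily large positive and negative times, and its excursions have uniformly bounded radius. For large $R$, the bounded orbits are unchanged.

**Lemma 4 (insertion).** *Let $\Lambda$ be a Morse set of a system on a closed manifold or a compact trapping region. Suppose that near $\Lambda$, in possibly time-dependent coordinates, the system is the product of a system $X'$ and a linear field of type $(a,b)$, with $\Lambda=\Lambda'\times\{0\}$. Let a plug of type $(a,b)$ have pieces $\Pi_1,\dots,\Pi_k$.*

*Then a modification in an arbitrarily small neighbourhood of $\Lambda$ replaces $\Lambda$ by the Morse sets $\Lambda'\times\Pi_1,\dots,\Lambda'\times\Pi_k$, with product dynamics near them. The same holds for round plugs and the field $(0,-z)$.*

*Proof.* Let $O$ be an isolating product neighbourhood of $\Lambda$ inside its slab. The Lyapunov function drops by a definite amount on any orbit segment that starts close to $\Lambda$ and leaves $O$. So there is a smaller neighbourhood $O'$ such that orbit segments with both ends in $\bar O'$ stay in $O$.

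Match the plug $Y$ with the given field $Y_0$ at infinity, and shrink it by a homothety of the Euclidean factor. Use the system
$$\big(X',\ Y_0+\chi\,(Y-Y_0)\big),$$
where $\chi$ is a cutoff in the first factor, equal to 1 near $\Lambda'$. We can arrange that the change is supported in $O'$. The filtration is then unaffected.

A new full orbit in the slab meets $O'$ at arbitrarily large positive and negative times. Otherwise it would contain an old half-orbit that stays in the slab without converging to $\Lambda$. Hence the orbit stays in $O$. Its first component then lies in $\Lambda'$, and its second component is a bounded orbit of $Y$. ∎

The same proof applies to a Morse set that is a disjoint union of such products, with a one-piece plug inserted in each. The new Morse set is the union of the new sets.

The next lemma turns noninvertible maps into plugs by a Hénon-type lift.

**Lemma 5.** *Let $L$ be a diagonal matrix with $a$ entries greater than 1 and the others $0$. Let $g:\mathbb R^m\to\mathbb R^m$ be continuous, with $g-L$ bounded. Let $\emptyset=X_0\subset\dots\subset X_l$ be compact sets such that all bounded full orbits lie in $X_l$ and, for $i<l$, $g$ maps a neighbourhood of $X_i$ into $X_i$. Let $K_i$ be the compact union of the full orbits in $X_i\setminus X_{i-1}$.*

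*Suppose that near $K_i$ the map $g$ is smooth with values in a submanifold $Y_i\supset K_i$, whose components may have different dimensions. Suppose that in some frame $Dg|_{TY_i}$ is locally constant and diagonal, with entries of modulus greater than 1, of which only the last may be negative.*

*Then there is a system on $\mathbb R^{2m}$, linear of type $(a,2m-a)$ outside a compact set, with a Morse decomposition into hyperbolic sets $\Lambda_1,\dots,\Lambda_l$ such that:*

* *At time $0$, $\Lambda_i$ is close to $K_i\times\{0\}$. Near it the time-one map is $(x,y)\mapsto(g(x)+\varepsilon y,-\varepsilon x)$.*
* *The bundle $E^u(\Lambda_i)$ has rank $\dim Y_i$ and is almost trivial. It is trivial if all the entries are positive.*

*Proof.* Let $g'$ be smooth, uniformly $\varepsilon$-close to $g$, and equal to $g$ on a fixed neighbourhood of the $K_i$. Put
$$F(x,y)=(g'(x)+\varepsilon y,-\varepsilon x),\qquad A(x,y)=(Lx+\varepsilon y,-\varepsilon x).$$
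For small $\varepsilon$, the eigenvalues of $A$ are $\pm i\varepsilon$ or positive, and $A=e^B$ with $B$ of the stated type.

The map $FA^{-1}$ is the time-one map of the bounded field $\big((g'-L)(-y/\varepsilon),0\big)$. Cut this field off outside a large ball. Since $A$ is hyperbolic, all bounded orbits lie in a ball independent of the cutoff, so they are unchanged. Suspension gives the system.

Bounded $F$-orbits satisfy $x_{j+1}=g'(x_j)-\varepsilon^2x_{j-1}$. They are therefore uniformly bounded, and $(x_j)$ is an $O(\varepsilon)$-pseudo-orbit of $g$. Choose nested open sets $O_i\supset X_i$ with $g(O_i)\subset X_i$ for $i<l$, and put $O_0=\emptyset$ and $O_l=\mathbb R^m$. For $i<l$, once $x_j\in O_i$, all later terms are $O(\varepsilon)$-close to $X_i$.

Hence the sets $\Lambda_i$ of bounded orbits with all $x_j\in O_i\setminus O_{i-1}$ form a Morse decomposition. By compactness, $\Lambda_i$ lies in any given neighbourhood of $K_i\times\{0\}$ when $\varepsilon$ is small.

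There $F$ is $C^1$-close to $F_0(x,y)=(g(x),0)$. Over $K_i$, the map $DF_0$ preserves the splitting $TY_i\oplus\ker DF_0$. It expands the first summand and kills the second. The cone criterion shows that $\Lambda_i$ is hyperbolic, with $E^u$ close to $TY_i$.

So $E^u$ has a frame in which $DF$ is close to the given diagonal matrices. Over the suspension, $E^u$ is the sum of a trivial bundle and the line bundle defined by the sign of the last entry. This line bundle embeds in the trivial plane bundle: make a half-turn during each unit of time for which the sign is negative. ∎

## 5. Three plugs

### Changing the index of a saddle

**Lemma 6.** *For each $q\ge1$ there is a plug of some type $(1,b(q))$ with a single piece, which is tame of index $1+q$.*

*Proof.* Choose a smooth $h:\mathbb R\to\mathbb R$ with $h(w)=2w$ for $|w|\ge1$, such that $h^{-1}[-\frac32,\frac32]$ consists of three intervals on which $h$ is affine, with slopes of signs $+,-,+$. Let $\rho$ equal 1 on these intervals and be supported in disjoint neighbourhoods of them in $(-1,1)$. Let $d(w)$ equal $2,4,2$ on those neighbourhoods.

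Define $\sigma:\mathbb C\times\mathbb R\to\mathbb C\times\mathbb R$ by
$$\sigma(z,w)=(0,2w)\ \text{ if }|w|\ge1,\qquad 
\sigma(z,w)=\big(\rho(w)(z/|z|)^{d(w)},\,h(w)\big)\ \text{ if }|z|\ge\tfrac12 .$$
The boundary of the remaining solid cylinder is mapped into
$$P=(S^1\times\mathbb R)\cup\big(\mathbb C\times\{|w|\ge\tfrac32\}\big)\simeq S^2$$
with degree $\pm(2-4+2)=0$. So $\sigma$ extends continuously over the cylinder with values in $P$.

On $\mathbb C^q\times\mathbb R$, let $\sigma_i$ act as $\sigma$ on $(z_i,w)$, and put $g=\sigma_q\cdots\sigma_1$. Then $g-(0,2^qw)$ is bounded.

Along a bounded full orbit, $|w|<1$ at every intermediate step. Hence every $z_i$ lies on $S^1$, and $w$ always lies in the interior of one of the three intervals. Near these orbits, $g$ is smooth with values in $\mathbb T^q\times\mathbb R$. Its derivative on that submanifold is $\operatorname{diag}(d_1,\dots,d_q,\mu)$, with $d_i\in\{2,4\}$ and $|\mu|>1$.

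Apply Lemma 5 with $l=1$, stabilise, and use Lemma 1(a). ∎

Inserting this plug *raises* an index by $q$. It requires one expanding and $b(q)$ contracting linear directions. Inserting its time reversal *lowers* an index by $q$. That requires $b(q)$ expanding linear directions and one contracting one.

### Replacing a sink

**Lemma 7.** *For all large $k$ there is a plug of some type $(0,m)$ with eleven tame pieces, of indices $k,k-2,\dots,k-20$ in this order.*

*Proof.* We extend the doubling map $g$ of $\mathbb T^k$ over a contractible complex with eleven levels.

The following extension is used repeatedly. Suppose $g$ acts on $Z$ and $\alpha:S^{j-1}\to Z$, with $j\ge2$, satisfies $g\alpha\simeq\alpha\delta$, where $\delta$ has degree $d\ge1$. Then $g$ extends to $Z\cup_\alpha D^j$ as follows. Take $d$ disjoint small discs of equal radius, centred on the first axis, and map each by a homothety onto $D^j$. The homotopy $g\alpha\simeq\alpha\delta$ allows the rest of $D^j$ to be mapped into $Z$. We take this extension constant along the lines of a boundary collar.

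**Step 1: the first four levels.** Write $\mathbb T^k=\mathbb T^a\times\mathbb T^8$, with base point $0$.

* Let $X_1=\mathbb T^k$.
* Form $X_2$ by attaching $\mathbb T^a\times[0,1]$, with one end identified with $\mathbb T^a\times\{0\}$ and the other end collapsed to $0$. Put $g(\theta,t)=(2\theta,h(t))$. Here $h$ is monotone, equals $0$ near $0$ and $1$ near $1$, and has one interior fixed point, near which it is affine and expanding.
* Form $X_3$ by attaching a 2-disc along the loop $\{0\}\times[0,1]$. Extend $g$ with $d=1$, taking $Z$ to be this loop.
* Form $X_4$ by attaching $\mathbb T^a\times D^2$ along $\mathbb T^a\times S^1$, for each of the eight coordinate circles of $\mathbb T^8$. Use doubling on $\mathbb T^a$ and the extension with $d=2$ on $D^2$.

Let $C_1$ be the union of the images of all the manifolds attached so far. It is $g$-invariant. It is also contractible: retract the eight sets $\mathbb T^a\times D^2$ onto $\mathbb T^a\times\{0\}$ and collapse the disc of $X_3$, which leaves the reduced cone on $\mathbb T^a$.

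**Step 2: the other seven levels.** Let $Y^{(i)}$ be the $i$-skeleton of $\mathbb T^8$. Suppose $2\le i\le 8$, and $C_{i-1}$ is contractible and invariant, with $C_{i-1}\cap\mathbb T^k=\mathbb T^a\times Y^{(i-1)}$. Put $Z=C_{i-1}\cup(\mathbb T^a\times Y^{(i)})$.

Collapsing $C_{i-1}$ is a homotopy equivalence that commutes with $g$. It sends $Z$ to a wedge of invariant copies of $S^i\wedge\mathbb T^a_+$.

For $I\subset\{1,\dots,a\}$, let $\pi_I:\mathbb T^a_+\to S^{|I|}$ be the projection onto the smash product of the circles in $I$. Since $i\ge2$, homotopy classes of based maps out of $S^i\wedge\mathbb T^a_+$ form an abelian group. The sum
$$\pi=\sum_I \mathrm{id}\wedge\pi_I:\ S^i\wedge\mathbb T^a_+\longrightarrow\bigvee_I S^{i+|I|}$$
is a homology isomorphism of simply connected complexes, hence a homotopy equivalence.

Precomposition with $g$ is a homomorphism of this abelian group, because the factor of $g$ on $S^i$ acts as multiplication by $2^i$. Each $\pi_I$ commutes with doubling. Therefore $\pi g\simeq\Delta\pi$, where $\Delta$ preserves each sphere $S^j$ of the wedge and has degree $2^j$ on it.

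A homotopy inverse now gives maps $\alpha:S^j\to Z$ whose wedge is a homotopy equivalence, and such that $g\alpha\simeq\alpha\delta$ with $\deg\delta=2^j$. Attach a disc along each of them to form $X_{i+3}$, and extend $g$ as above. The union $C_i$ of $Z$ and these discs is contractible and invariant. At the end, $X=X_{11}=C_8$ is contractible, and all attached discs have dimension at most $k+1$.

**Step 3: passage to Euclidean space.** Because $g$ is constant along collar lines, it maps a neighbourhood of each $X_i$ in $X$ into $X_i$.

Embed $X$ in a Euclidean space, starting with $\mathbb T^k\subset\mathbb C^k$ and adding one attached manifold $P$ at a time. Let $\iota$ be the standard embedding of $P$, and let $\alpha$ be its attaching map, extended constantly along collar lines. Let $\tau$ be the collar coordinate, equal to $0$ on $\partial P$ and to $1$ off the collar. Send old points $x$ to $(x,0,0)$, and send $p\in P$ to
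$$\big((1-\tau)\alpha(p),\ \tau\iota(p),\ \tau\big).$$
The sets $K_i$ of Lemma 5 avoid the collars. Near $K_i$, the space $X_i$ is thus a manifold $Y_i$ whose components are open subsets of affine spaces, standard tori, or products of the two.

As a contractible compact absolute neighbourhood retract, $X$ is a retract of the ambient space. Extend $g$ by precomposing with a retraction. Then precompose with a map, supported close to the $K_i$, that fixes $Y_i$ and equals the nearest-point projection to $Y_i$ near $K_i$. The affected points are still mapped into $X_i$. So Lemma 5 applies, with $L=0$ and all diagonal entries positive.

**Step 4: correcting the indices.** The first four Morse sets have indices $k$, $k-7$, $2$ and $k-6$. Each later one is a disjoint union of pieces, one for each attached disc, with index equal to the dimension $j$ of that disc.

Near $K_i$, the map $g$ has an affine expanding direct factor: the interval coordinate for $i=2$, and all disc coordinates except the first for $i\ge3$. The lift in Lemma 5 respects this product. It gives the same number of linear expanding directions, and the other factor has trivial $E^u$ by the same proof. Stabilisation supplies any number of linear contracting directions.

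Use Lemmas 4 and 6 to give every part of the $i$-th Morse set the index $k-2(i-1)$. The first set needs no change, and raising is always possible on the others. Lowering is needed only for discs with $j>k-20$, and then by at most $21$. Such a disc has $j-1\ge k-20$ linear expanding directions. This suffices once $k-20\ge\max_{q\le21}b(q)$.

All the resulting unstable bundles are almost trivial. Stabilise once more and apply Lemma 1(a). ∎

### Replacing an attracting circle

The preceding plugs use many contracting directions. The next one has stable ranks at most 4 in every dimension.

**Lemma 8.** *For each $p\ge1$ there is a round plug on $S^1\times\mathbb R^{p+3}$ with two pieces, of indices $p$ and $p+1$ in this order, both with trivial $E^s$. Its field vanishes at a point $(t_0,0)$ whose orbit belongs to the first piece.*

*Proof.* **Step 1: a solenoid.** Iterating the standard tubular neighbourhood $S^1\times\mathbb R^d\subset\mathbb R^{d+1}$ of a round circle gives open embeddings
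$$\mathbb T^p\times\mathbb R\subset\mathbb T^{p-1}\times\mathbb R^2\subset\dots\subset\mathbb R^{p+1}.$$
Let $U=\mathbb T^p\times[-1,1]\times D^2\subset\mathbb R^{p+1}\times\mathbb C$.

For a large ball $B^d$, $d\geq1$, consider the embedding of $S^1\times B^d\times D^2$ into $\mathbb R^{d+1}\times\mathbb C$ given by
$$(\theta,x,y)\mapsto(3\theta,\ x,\ y/10+e^{i\theta}/2).$$
It is isotopic to the inclusion. The core circles are isotopic because $d+3\ge4$. The framings agree because the derivatives along the cores represent three times and once the generator of $\pi_1GL^+_{d+3}=\mathbb Z/2$.

Extend this isotopy with compact support. Do this fibrewise over $\mathbb T^{i-1}$, with $d=p+1-i$, for each $i$. Compose the results and a contraction in $x$. We obtain a diffeomorphism $\Psi$ of $\mathbb R^{p+3}$, compactly isotopic to the identity, which on $U$ has the form
$$\Psi(\theta,x,y)=\big(3\theta,\ x/10,\ 10^{-p}y+c(\theta)\big)\in\operatorname{int}U .$$
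The solenoid $S=\bigcap_{j\ge0}\Psi^j(U)$ is hyperbolic of index $p$. Its stable bundle is tangent to the fibres, where the derivative is constant, positive and diagonal.

Move the origin to a fixed point in $S$. We may assume that the isotopy fixes $0$, after correcting it by cut-off translations.

**Step 2: the map.** Let $B$ be a closed ball about $0$ containing $\operatorname{supp}\Psi$ and $U$. Choose the following smooth data.

* A field $v$ on $S^1$ with exactly two zeros, both simple, $t_0$ attracting and $t_1$ repelling, and a closed arc $J$ on which $v>0$.
* A function $\psi\ge0$ on $\mathbb R^{p+3}$ that vanishes near $\Psi(U)$ and equals $1+\max|v|$ outside $U$, and a compactly supported cutoff $\beta$ equal to 1 on $B$.
* A function $\kappa:S^1\to(0,1]$ equal to 1 outside $J$.
* Radial diffeomorphisms $R_t$ with $R_tz=\kappa(t)z$ on $B$, $|R_tz|<|z|$ outside $B$, and $R_tz=z/e$ far away.

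Define $f(t,z)=(t',z')$, where $z'=\Psi(R_tz)$ and $t'$ is the image of $t$ under the time-$\eta$ map of the circle field $\beta(z')(v+\psi(z'))$.

This diffeomorphism is compactly isotopic to $(t,z)\mapsto(t,z/e)$ through maps fixing $(t_0,0)$. So it suspends to a system of the required form. All its bounded full orbits lie in $S^1\times B$.

**Step 3: the bounded orbits.** Fix $\eta$ small. An orbit in $S^1\times B$ crosses $J$ only in the positive direction, visits the middle third of $J$ on the way, and takes a number of steps bounded independently of $\kappa$.

Make $\kappa$ very small on that middle third. Since $\Psi$ is Lipschitz and fixes $0\in\operatorname{int}U$, every crossing then ends with $z\in U$. From that time on, $z$ stays in $U$ and $t$ follows $v$ to $t_0$. Hence a bounded full orbit crosses $J$ at most once.

Before the crossing, or at all times if there is none, $z_{j+1}=\Psi(z_j)$. If $z_j\notin U$ at such a time, the same holds at all earlier times. Then $t$ advances by a definite amount at every earlier step, which forces earlier crossings. So $z_j\in U$ at all these times. Hence $z_j\in S$ and $t$ follows $v$.

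Every bounded orbit therefore lies in $\{t_0\}\times S$, lies in $\{t_1\}\times S$, or runs from the second set to the first. Near both sets $f$ is a product, which gives the stated indices and trivial stable bundles. ∎

## 6. Proof of Theorem A

**Step 1: constants.** Fix $k\ge25$ large enough for Lemma 7. Stabilise the plugs of that lemma for $k$ and for $k+23$ to a common dimension $m$. For large $n$, write
$$n=2r+p,\qquad 2^{m+9}\mid r,\qquad 7\le p<7+2^{m+10}.$$
Thus $m$ and $p$ are bounded independently of $n$, while $r\to\infty$.

**Step 2: a gradient flow.** A critical point of index $j\le n-2$ can be replaced locally by a critical circle of index $j$ and, above it, a critical point of index $j+2$. To do so, replace $|z|^2$ in two of the positive coordinates by a radial function with a local maximum at $0$ and a small circle of minima.

Apply this move to the minimum of the height function on $S^n$, and the dual move to the maximum. The level between the new points of indices $2$ and $n-2$ is a sphere. In it, the belt sphere of the first point and the attaching sphere of the second can be isotoped into opposite hemispheres. So we may exchange the two critical values [18, §4].

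Between these values, create a cancelling pair of indices $r-1$ and $r$ [18, §8]. Apply the local move to the point of index $r$. We obtain critical sets $c_0,\dots,c_6$, listed by increasing value in the table below. Take a descending gradient-like field that is standard in small Morse–Bott charts. These charts are balls or products of a circle and a ball.

Let $N$ be a sublevel set with boundary between $c_2$ and $c_3$. Let $D$ be the closed $r$-disc obtained by following the unstable manifold of one point of $c_3$ slightly into $N$, and put $\Sigma=\partial D\subset\operatorname{int}N$. Since the pair was cancelling, $\Sigma$ runs once over the $(r-1)$-handle of $c_2$. So the collapse $N\to S^{r-1}$ onto that handle has degree $\pm1$ on $\Sigma$.

**Step 3: inserting the plugs.** Use Lemma 4 as follows.

| Critical set | Morse index | Operation | Resulting stable ranks |
|---|---|---|---|
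| $c_0$, circle | $0$ | described below | 22 values in $[3,m+4]$ |
| $c_1$, point | $n-2$ | lower by $m+4$ | $m+6$ |
| $c_2$, point | $r-1$ | raise by $p+3$ | $r-2$ |
| $c_3$, circle | $r$ | Lemma 8 with parameter $p$, then lower the second piece by 3 | $r,\ r+2$ |
| $c_4$, point | $r+2$ | raise by $p-6$ | $r+4$ |
| $c_5$, point | $2$ | raise by $m+4$ | $n-m-6$ |
| $c_6$, circle | $n-1$ | time reversal of the operation at $c_0$ | 22 values in $[n-m-4,n-3]$ |

At $c_0$, first insert the round plug with parameter $p_0=n-m-4$. In the remaining $m$ contracting directions, insert the sink plug for $k+23$ at its first piece and the sink plug for $k$ at its second. The resulting indices are
$$p_0+k+23,\ p_0+k+21,\ \dots,\ p_0+k-19 .$$

All raisings and lowerings are by amounts bounded independently of $n$. So for large $n$ there are enough linear directions to carry them out.

We obtain a Morse decomposition into pieces whose stable ranks $s_i$ increase by at least 2 at each step. By Lemmas 6, 7, 8 and 1(b), every piece is tame in its chart. The piece $\Lambda_{i_0}$ of stable rank $r$ is framed.

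Place the stationary point of Lemma 8 at the centre of $D$, and make the subsequent lowering away from $\hat D$. The field on $D\setminus\operatorname{int}N$ is then unchanged. So $\hat N\cup\hat D$ is forward invariant, and its orbits converge to pieces $\Lambda_i$ with $i\le i_0$.

Take a filtration and replace $W_{i_0-1}$ by $\hat N$. Push the smaller domains forward by the flow until they lie in its interior. Push the larger domains backward until $\hat N\cup\hat D\subset\operatorname{int}W_{i_0}$. For this filtration:

* the slabs with $i<i_0$ lie over $N$;
* the slab with $i=i_0$ lies over $S^n\setminus\Sigma$;
* the slabs with $i>i_0$ lie over $S^n\setminus D$.

**Step 4: flags.** By the disc theorem, we may identify $S^n$ with the unit sphere of $\mathbb R^{n+1}$ so that $\Sigma=S^n\cap\mathbb R^r$ and $D$ is a hemisphere of $S^n\cap\mathbb R^{r+1}$.

Let $\phi_x:\mathbb R^r\to T_xS^n$ be orthogonal projection. It is injective for $x\notin\Sigma$, and has kernel $\mathbb Rx$ for $x\in\Sigma$. We define subbundles $V^j$ of rank $j$ on three regions.

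*On $S^n\setminus\Sigma$,* put $V^r=\phi(\mathbb R^r)$.

*On the contractible set $S^n\setminus D$,* complete $\phi(e_1),\dots,\phi(e_r)$ to a frame. For $j>r$, let $V^j$ be the span of its first $j$ vectors.

*Near $N$,* the degree statement in Step 2 gives a smooth map $\nu$ to the unit sphere of $\mathbb R^r$ with $\nu(x)=x$ on $\Sigma$. Then $\phi_x$ is injective on $\nu(x)^\perp$ at every point. Since $2^{m+9}$ divides $r$, the space $\mathbb R^r$ carries anticommuting orthogonal complex structures $J_1,\dots,J_{m+9}$. The vectors $\nu,J_1\nu,\dots,J_{m+9}\nu$ are orthonormal. Put
$$V^j=\phi\big(\operatorname{span}(J_1\nu,\dots,J_j\nu)\big)\quad(j\le m+7),$$
$$V^{r-3}=\phi\big(\{\nu,J_{m+8}\nu,J_{m+9}\nu\}^\perp\big),\qquad V^{r-1}=\phi(\nu^\perp).$$

These bundles are nested wherever two of them are defined. Set $V_{i_0}^\pm=V^r$, and $V_i^\pm=V^{s_i\pm1}$ for $i\ne i_0$. By Step 3, these bundles are defined near the corresponding slabs and satisfy hypothesis 1 of Proposition 3.

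**Step 5: hypothesis 2.** The pieces are tame and $\Lambda_{i_0}$ is framed. So it suffices to show that, over each piece, the flag $V_i^-\subset V_i^+$ is homotopic to a constant flag in the chart. A subbundle lying between the two terms can then be carried along the homotopy.

With one exception, the flag is defined on the whole chart, is independent of time, and is orientable there. The chart is contractible or homotopy equivalent to a circle. The oriented Grassmannian and the oriented flag manifold
$$SO(n)\big/\big(SO(s-1)\times SO(2)\times SO(n-s-1)\big)$$
are simply connected. So the flag is homotopic to a constant one.

The exception is the piece of stable rank $r+2$, whose chart meets $D$. This piece lies in a submanifold of dimension bounded independently of $n$, namely the product of the time circle and the coordinate spaces of the two plugs inserted at $c_3$. Near the piece in that submanifold, the flag $V^{r+1}\subset V^{r+3}$ is given by an $(r+3)$-frame. The Stiefel manifold of such frames in $\mathbb R^n$ is $(n-r-4)$-connected. For large $n$, the frame is therefore homotopic to a constant one.

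Proposition 3 now gives a $C^\infty$ quasi-Anosov diffeomorphism of $S^n$. It is isotopic to the time-one map of a system, and hence to the identity. By Mañé's theorem, it and all sufficiently $C^1$-close diffeomorphisms are expansive. ∎
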